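# Sharp estimates for sections of the difference body

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a convex body $K\subset\mathbb R^n$ and an $m$-dimensional subspace $F$ we prove that
$$
\operatorname{vol}\big((K-K)\cap F\big)\le 16^m\left(\min\Big(\sqrt{\tfrac nm},\sqrt m\Big)\right)^m\cdot\max_{x\in\mathbb R^n}\operatorname{vol}\big(K\cap(F+x)\big).
$$
For every $m\le n$ the inequality fails if $16$ is replaced by a number less than $1$. This improves both the upper and the lower estimate of Rudelson and closes the gap between them in all dimensions. We also find the exact constant in the estimate that does not depend on $n$, and we prove a covering version of the inequality.

## 1. Introduction

The difference body of a convex body $K\subset\mathbb R^n$ is the set $K-K$ of all differences of two points of $K$. Its volume is controlled by the inequality of Rogers and Shephard [R-S],
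$$
\operatorname{vol}(K-K)\le\binom{2n}{n}\operatorname{vol}(K).
$$
Throughout, vol is the Lebesgue measure of the appropriate dimension, $\omega_k=\operatorname{vol}(B_2^k)$, $\omega_0=1$, and $C,c$ are positive absolute constants, not necessarily the same at each occurrence.

Rudelson [R1] studied the corresponding question for sections. For an $m$-dimensional linear subspace $F$, $1\le m\le n$, put
$$
R(K,F)=\left(\frac{\operatorname{vol}((K-K)\cap F)}{\max_{x\in\mathbb R^n}\operatorname{vol}(K\cap(F+x))}\right)^{1/m},
$$
and let $R(m,n)$ be the supremum of $R(K,F)$ over all $K$ and $F$. He proved that
$$
c\,\min\Big(\sqrt{\log\big(\tfrac nm+1\big)},\sqrt m\Big)\le R(m,n)\le C\min\Big(\frac nm,\sqrt m\Big).
$$
The two sides have the same order when $m$ is at most logarithmic in $n$ and when $m$ is proportional to $n$.

The upper estimate was used in [R2] to bound distances between non-symmetric convex bodies; that problem has since been treated by other methods [B-K], [B]. Alonso-Gutiérrez, González and Jiménez [A-G-J] gave a shorter proof of the bound $Cn/m$. Roysdon [Ro] obtained bounds of this order for measures with radially decreasing densities. Related inequalities for sections through the barycenter are due to Tziotziou [T]. As far as we know, the order of neither of Rudelson's estimates has been improved.

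We show that the correct order of $R(m,n)$ is
$$
\tau(m,n)=\min\Big(\sqrt{\frac nm},\sqrt m\Big).
$$
Put $\kappa_m=m\,\omega_m/\omega_{m-1}$.

**Theorem 1.** *For every convex body $K\subset\mathbb R^n$ and every subspace $F$ of dimension $m$,*
$$
R(K,F)\le\min\Big(16\sqrt{\frac nm},\ \kappa_m\Big).
$$
*Here $\kappa_m\le\sqrt{2\pi m}$, so that $R(K,F)\le16\,\tau(m,n)$.*

Both terms of the minimum are needed, and the second one is exact.

**Theorem 2.** *For all $1\le m\le n$ there are a convex body $K\subset\mathbb R^n$ and an $m$-dimensional subspace $F$ with*
$$
R(K,F)\ge\tau(m,n).
$$
*Moreover, $\lim_{n\to\infty}R(m,n)=\kappa_m$ for every $m$.*

Thus
$$
\tau(m,n)\le R(m,n)\le16\,\tau(m,n)\qquad\text{for all }1\le m\le n.
$$
In particular, Rudelson's bound $C\sqrt m$ is sharp up to $m=\sqrt n$, while his bound $Cn/m$ can be replaced by its square root. The largest value of $R(m,n)$ for a given $n$ is of order $n^{1/4}$. It was previously known to lie between $c\sqrt{\log n}$ and $Cn^{1/3}$. We do not determine the exact value of $R(m,n)$ for general $m$ and $n$, and the constant $16$ is not claimed to be optimal.

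The volume estimate can be strengthened to a comparison of shapes. Let $N(A,B)$ be the least number of translates of $B$ needed to cover $A$.

**Theorem 3.** *Let $K$ and $F$ be as in Theorem 1. Let $Z\subset F$ be a translate of a section of $K$ of maximal volume among those parallel to $F$. Then*
$$
N\big((K-K)\cap F,\ \tau(m,n)\,Z\big)\le C^m.
$$

As a consequence, the estimate of order $\tau(m,n)$ holds for an arbitrary measure on $F$; see Section 4.

## 2. Upper estimate

Most of this section is devoted to the bound $16\sqrt{n/m}$. We first reduce it to an inequality of Blaschke–Santaló type for kernels of finite rank. We then prove that inequality by minimizing an entropy functional and testing the minimizer on a pair of correlated random vectors. The bound $\kappa_m$ is proved at the end by a separate short argument.

Write $\mathbb R^n=\mathbb R^m\times\mathbb R^d$, where $F=\mathbb R^m$ and $d=n-m$. Let $D$ be the projection of $K$ onto $\mathbb R^d$. For $y\in D$ put
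$$
K_y=\{x\in\mathbb R^m\mid (x,y)\in K\},\qquad A_y=K_y-K_y .
$$
Let $L=(K-K)\cap F$. Then
$$
L=\bigcup_{y\in D}A_y,\qquad (1-t)K_y+tK_{y'}\subset K_{(1-t)y+ty'}\quad(0\le t\le1).\tag{1}
$$

The main tool is the following statement. For $d=0$ it is the Blaschke–Santaló inequality with a non-optimal constant.

**Proposition.** *Let $U,V\subset\mathbb R^m$ be origin-symmetric convex bodies. Let $a_0,\dots,a_d$ be bounded even Borel functions on $U$, and let $b_1,\dots,b_d$ be bounded even Borel functions on $V$. Assume that*
$$
M(u,x):=a_0(u)+\sum_{i=1}^d a_i(u)b_i(x)\ge\langle u,x\rangle\qquad\text{for all }u\in U,\ x\in V.
$$
*If $\overline M$ is the average of $M$ over $U\times V$, then*
$$
\big(\operatorname{vol}(U)\operatorname{vol}(V)\big)^{1/m}\le\frac{4\pi e}{m}\sqrt{\frac{m+d}{m}}\cdot\overline M .
$$

**Proof of the bound $16\sqrt{n/m}$.** The case $d=0$ follows from the Rogers–Shephard inequality, so let $d\ge1$. Translate $K$ so that $0$ is an interior point. For every $\varepsilon>0$ there is a smooth strictly convex body $K'$ with $K\subset K'\subset(1+\varepsilon)K$, and then $R(K,F)\le(1+\varepsilon)R(K',F)$. Hence we may assume that $K$ is smooth and strictly convex.

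Let $h$ denote the support function, and put
$$
w(u,y)=h_{A_y}(u)=h_{K_y}(u)+h_{K_y}(-u).
$$
By (1), $w(u,\cdot)$ is concave on $D$. It is also differentiable in the interior of $D$. Indeed, for $u\ne0$ the function $y\mapsto h_{K_y}(u)$ describes the upper boundary of the image of $K$ under the map $(x,y)\mapsto(\langle u,x\rangle,y)$, and this image is a smooth body. Near an interior point of $D$ the concave functions $w(\theta,\cdot)$, $\theta\in S^{m-1}$, lie between two positive constants, so they are uniformly Lipschitz there. Consequently the volume of the polar body,
$$
\operatorname{vol}(A_y^\circ)=\frac1m\int_{S^{m-1}}w(\theta,y)^{-m}\,d\theta,
$$
is continuous in the interior of $D$ and can be differentiated under the integral sign.

By strict convexity, the diameter of $K_y$ tends to $0$ as $y$ approaches $\partial D$. Hence $\operatorname{vol}(A_y^\circ)$ attains its minimum at an interior point $y_0$. Put
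$$
U=A_{y_0}^\circ,\qquad v(u)=\nabla_y w(u,y_0)\in\mathbb R^d .
$$
The map $v$ is Borel, even, positively homogeneous of degree one, and bounded on $U$. At the minimum point,
$$
0=\int_{S^{m-1}}w(\theta,y_0)^{-m-1}v(\theta)\,d\theta=(m+1)\int_U v(u)\,du.\tag{2}
$$

For $x\in L$ let $y(x)$ be the point of least Euclidean norm in the non-empty compact convex set $\{y\in D\mid x\in A_y\}$. The map $x\mapsto y(x)$ is even, since each $A_y$ is symmetric. It is Borel, since the set $\{(x,y)\mid x\in A_y\}$ is compact and hence $|y(x)|$ is lower semicontinuous and the graph of $y(\cdot)$ is Borel. Define
$$
M(u,x)=w(u,y_0)+\langle v(u),\,y(x)-y_0\rangle,\qquad u\in U,\ x\in L .
$$
By concavity, $M(u,x)\ge w(u,y(x))\ge\langle u,x\rangle$. By (2), $\overline M$ is the average of $w(\cdot,y_0)$ over $U$. Since $w(\cdot,y_0)$ is the norm with unit ball $U$, we get $\overline M=m/(m+1)$. The Proposition with $V=L$ gives
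$$
\big(\operatorname{vol}(U)\operatorname{vol}(L)\big)^{1/m}\le\frac{4\pi e}{m+1}\sqrt{\frac nm}.\tag{3}
$$

Kuperberg's form [K] of the Bourgain–Milman inequality says that $\operatorname{vol}(A)\operatorname{vol}(A^\circ)\ge\pi^m/m!$ for every origin-symmetric convex body $A\subset\mathbb R^m$. Apply it to $A_{y_0}$, and apply the Rogers–Shephard inequality to $K_{y_0}$. This gives
$$
\operatorname{vol}(U)\ge\frac{\pi^m\,m!}{(2m)!\,\operatorname{vol}(K_{y_0})}.
$$
Together with (3), we obtain
$$
\left(\frac{\operatorname{vol}(L)}{\operatorname{vol}(K_{y_0})}\right)^{1/m}\le4e\sqrt{\frac nm}\,\prod_{j=0}^{m-1}\Big(1+\frac j{m+1}\Big)^{1/m}\le 16\sqrt{\frac nm},
$$
because the product is at most $\exp\int_0^1\log(1+t)\,dt=4/e$. $\square$

To prove the Proposition we need a coupling of two even densities in which the inner product is of first order in a parameter $\rho$, while correlations of even functions are of second order. Let $H(p)=-\int p\log p$ be the entropy of a probability density $p$.

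**Lemma.** *Let $p,q$ be even probability densities on $\mathbb R^m$ with bounded supports and finite entropies, and let $0<\rho\le1$. There are jointly distributed random vectors $X,Y$ with densities $p,q$ such that*
$$
\mathbb E\langle X,Y\rangle\ge\frac{\rho m}{2\pi e}\exp\Big(\frac{H(p)+H(q)}m\Big),\tag{i}
$$
*and, for all even $f\in L_2(p)$, $g\in L_2(q)$ with $\int fp=\int gq=0$,*
$$
|\mathbb E f(X)g(Y)|\le\rho^2\,\|f\|_{L_2(p)}\|g\|_{L_2(q)}.\tag{ii}
$$

For $\rho=1$, part (i) is the even case of Fathi's symmetrized Talagrand inequality [F]. The use of the Monge–Ampère equation below is standard in transport proofs of Gaussian inequalities, as in [CE]. The faster decay of even functions under the Ornstein–Uhlenbeck semigroup is classical; for its connection with the Blaschke–Santaló inequality see Nakamura and Tsuji [N-T].

**Proof.** Let $G,G'$ be independent random vectors with the standard Gaussian density $\gamma$. For $0\le t\le1$ put
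$$
G_t=tG+\sqrt{1-t^2}\,G',\qquad T_tf(z)=\mathbb E f\big(tz+\sqrt{1-t^2}\,G'\big).
$$
The operator $T_t$ multiplies Hermite polynomials of degree $j$ by $t^j$.

By the theorem of Brenier and McCann [Br], [Mc1], there is a convex function $\phi$ on $\mathbb R^m$ such that $\nabla\phi(G)$ has density $p$, and $\nabla\phi$ is unique almost everywhere. Since $p$ is even, uniqueness implies that $\nabla\phi$ is odd. The distributional Hessian of $\phi$ is a measure with values in the positive semidefinite matrices. Let $\nabla^2\phi$ be the density of its absolutely continuous part. By [Mc2, Theorem 4.4],
$$
\gamma(z)=p(\nabla\phi(z))\det\nabla^2\phi(z)\quad\text{for almost every }z.
$$
Taking logarithms and expectations, we get
$$
\mathbb E\log\det\nabla^2\phi(G)=H(p)-\frac m2\log(2\pi e).\tag{4}
$$
Define $\psi$ in the same way for $q$, and put
$$
X=\nabla\phi(G),\qquad Y=\nabla\psi(G_\rho).
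$$

The functions $f\circ\nabla\phi$ and $g\circ\nabla\psi$ are even and have Gaussian mean zero. Their Hermite expansions therefore contain only terms of degree at least $2$, and (ii) follows.

To prove (i), let $\nabla\phi=\sum_j\Phi_j$ and $\nabla\psi=\sum_j\Psi_j$ be the Hermite expansions, with $\Phi_j,\Psi_j$ of degree $j$. The function
$$
\Gamma(t)=\mathbb E\langle\nabla\phi(G),\nabla\psi(G_t)\rangle=\sum_{j\ge1}t^j\,\mathbb E\langle\Phi_j(G),\Psi_j(G)\rangle
$$
is continuous on $[0,1]$ and vanishes at $0$.

Fix $0<t<1$ and let $s=\sqrt t$. Let $J_\phi$ and $J_\psi$ be the Jacobian matrices of the smooth maps $T_s\nabla\phi$ and $T_s\nabla\psi$. The matrix $J_\phi$ equals $s$ times the image under $T_s$ of the distributional Hessian of $\phi$. So it is symmetric, and $J_\phi\succeq s\,T_s\nabla^2\phi\succeq0$. The same holds for $\psi$. Computing the Gaussian Dirichlet form in the Hermite basis, we get
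$$
\begin{aligned}
t\,\Gamma'(t)&=\sum_{j\ge1}j\,s^{2j}\,\mathbb E\langle\Phi_j(G),\Psi_j(G)\rangle=\mathbb E\operatorname{tr}\big(J_\phi(G)J_\psi(G)\big)\\
&\ge t\,\mathbb E\operatorname{tr}\big(T_s\nabla^2\phi(G)\cdot T_s\nabla^2\psi(G)\big)=t\,\mathbb E\operatorname{tr}\big(\nabla^2\phi(G)\,\nabla^2\psi(G_t)\big).
\end{aligned}
$$
The last equality follows from $T_sT_s=T_t$ and Tonelli's theorem, since the traces are non-negative.

For positive semidefinite $m\times m$ matrices, $\operatorname{tr}(AB)\ge m(\det A\det B)^{1/m}$. By Jensen's inequality and (4),
$$
\Gamma'(t)\ge m\exp\Big(\frac{\mathbb E\log\det\nabla^2\phi(G)+\mathbb E\log\det\nabla^2\psi(G_t)}m\Big)=\frac m{2\pi e}\exp\Big(\frac{H(p)+H(q)}m\Big).
$$
Integration over $(0,\rho)$ gives (i). $\square$

**Proof of the Proposition.** Since $M$ is even in $u$, it is non-negative. Adding an arbitrarily small constant to $a_0$, we may assume that $\inf M>0$. For even probability densities $p$ on $U$ and $q$ on $V$ with finite entropies, put
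$$
\lambda(p,q)=\int_U\int_V M(u,x)\,p(u)q(x)\,dx\,du,\qquad I(p,q)=m\log\lambda(p,q)-H(p)-H(q).
$$

The functional $I$ attains its minimum. Indeed, $\log\lambda$ is bounded, $H(p)\le\log\operatorname{vol}(U)$ and $H(q)\le\log\operatorname{vol}(V)$. So along a minimizing sequence both entropies are bounded. The densities are then uniformly integrable, and a subsequence converges weakly in $L_1$ to a pair of even probability densities. The functional $\lambda$ is a polynomial in the weakly continuous quantities $\int a_ip$ and $\int b_iq$, and $-H$ is weakly lower semicontinuous. Hence the limit is a minimizer.

Fix a minimizer $(p,q)$ and write $\lambda=\lambda(p,q)$. Comparison with the uniform densities gives
$$
\big(\operatorname{vol}(U)\operatorname{vol}(V)\big)^{1/m}\le\frac{\overline M}{\lambda}\exp\Big(\frac{H(p)+H(q)}m\Big).\tag{5}
$$

Next we bound the singular values of $M$ with respect to $p$ and $q$. Let $f,g$ be bounded even functions with
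$$
\int fp=\int gq=0,\qquad \int f^2p=\int g^2q=1,
$$
and put
$$
\sigma=\int_U\int_V M(u,x)f(u)g(x)\,p(u)q(x)\,dx\,du .
$$
For small $|\varepsilon|$ the densities $p_\varepsilon=(1+\varepsilon f)p$ and $q_\varepsilon=(1-\varepsilon g)q$ are admissible. With coefficients $\alpha_1,\alpha_2$ independent of $\varepsilon$, we have
$$
\begin{aligned}
\lambda(p_\varepsilon,q_\varepsilon)&=\lambda+\alpha_1\varepsilon-\sigma\varepsilon^2,\\
H(p_\varepsilon)+H(q_\varepsilon)&=H(p)+H(q)+\alpha_2\varepsilon-\varepsilon^2+O(|\varepsilon|^3).
\end{aligned}
$$
Using minimality and the inequality $\log(1+t)\le t$, we get
$$
0\le I(p_\varepsilon,q_\varepsilon)+I(p_{-\varepsilon},q_{-\varepsilon})-2I(p,q)\le2\varepsilon^2\Big(1-\frac{m\sigma}\lambda\Big)+O(|\varepsilon|^3).
$$
Therefore
$$
\sigma\le\frac\lambda m.\tag{6}
$$

Let $\tilde a_i=a_i-\int a_ip$ and $\tilde b_i=b_i-\int b_iq$. Then
$$
M(u,x)=\lambda+\alpha(u)+\beta(x)+\sum_{i=1}^d\tilde a_i(u)\tilde b_i(x),
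$$
where $\int\alpha p=\int\beta q=0$. The singular value decomposition writes the last sum as
$$
\sum_{i=1}^r\sigma_if_i(u)g_i(x),\qquad r\le d,\quad\sigma_i>0 .
$$
Here the $f_i$ are linear combinations of the $\tilde a_j$, orthonormal in $L_2(p)$, and the $g_i$ are linear combinations of the $\tilde b_j$, orthonormal in $L_2(q)$. The representation holds whenever $u$ lies outside a $p$-null set and $x$ lies outside a $q$-null set, so it holds almost surely for any coupling of $p$ and $q$. All $f_i,g_i$ are bounded, even and of mean zero. Thus (6) gives $\sigma_i\le\lambda/m$ for every $i$.

Apply the Lemma with $\rho=\sqrt{m/(m+d)}$. We obtain
$$
\begin{aligned}
\frac{\rho m}{2\pi e}\exp\Big(\frac{H(p)+H(q)}m\Big)&\le\mathbb E\langle X,Y\rangle\le\mathbb E M(X,Y)\\
&=\lambda+\sum_{i=1}^r\sigma_i\,\mathbb E f_i(X)g_i(Y)\le\lambda\Big(1+\frac{\rho^2d}m\Big)\le2\lambda .
\end{aligned}
$$
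Substituting this in (5) completes the proof. $\square$

**Remark.** Inequality (6) is in the spirit of results in which correlations are made small at a controlled cost in entropy, such as those of Eldan [E].

**Proof of the bound $\kappa_m$.** Let $Z=K_{y_1}$ be a section of maximal volume, and let $x\in L$, $x\ne0$. By (1), some section $K_y$ contains a translate of the segment $[0,x]$. Then $K_{(1-t)y_1+ty}$ contains a translate of $(1-t)Z+t[0,x]$. Hence, for $0\le t\le1$,
$$
(1-t)^m\operatorname{vol}(Z)+t(1-t)^{m-1}|x|\operatorname{vol}(P_{x^\perp}Z)\le\operatorname{vol}(Z),
$$
where $P_{x^\perp}$ is the orthogonal projection onto $x^\perp$ in $\mathbb R^m$. Differentiating at $t=0$, we get $|x|\operatorname{vol}(P_{x^\perp}Z)\le m\operatorname{vol}(Z)$. In other words,
$$
L\subset m\operatorname{vol}(Z)\cdot\Pi^*Z,
$$
where the polar projection body $\Pi^*Z$ is the unit ball of the norm $x\mapsto|x|\operatorname{vol}(P_{x^\perp}Z)$. Petty's projection inequality [P], [S] states that
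$$
\operatorname{vol}(Z)^{m-1}\operatorname{vol}(\Pi^*Z)\le(\omega_m/\omega_{m-1})^m.
$$
It follows that $\operatorname{vol}(L)\le\kappa_m^m\operatorname{vol}(Z)$.

Finally, if $\theta$ is uniformly distributed on $S^{m-1}$, then
$$
\mathbb E|\theta_1|=\frac{2\omega_{m-1}}{m\omega_m}=\frac2{\kappa_m}.\tag{7}
$$
For a standard Gaussian vector $G$ we have $\sqrt{2/\pi}=\mathbb E|G|\cdot\mathbb E|\theta_1|\le\sqrt m\,\mathbb E|\theta_1|$. So $\kappa_m\le\sqrt{2\pi m}$, and Theorem 1 is proved. $\square$

The minimum of two numbers does not exceed their geometric mean, which gives a bound independent of $m$.

**Corollary 1.** *For every convex body $K\subset\mathbb R^n$ and every non-zero subspace $F$, one has $R(K,F)\le7n^{1/4}$.* $\square$

Theorem 2 with $m=\lfloor\sqrt n\rfloor$ shows that the exponent $1/4$ cannot be lowered.

## 3. Lower estimate

In Rudelson's example the sections are indexed by a simplex whose vertices correspond to a net of the sphere. This requires a dimension exponential in $m$. To prove Theorem 2 we index the sections by positive semidefinite matrices, which requires only a quadratic dimension. As in [R1], the remaining dimensions are handled by splitting $F$ into blocks.

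For $k\ge1$ let $Q_k$ be the set of pairs $(x,\Sigma)$, where $x\in\mathbb R^k$ and $\Sigma$ is a symmetric $k\times k$ matrix, such that
$$
\operatorname{tr}\Sigma=1,\qquad\langle x,u\rangle^2\le\langle\Sigma u,u\rangle\quad\text{for all }u\in\mathbb R^k .
$$
Each of these inequalities defines a closed convex set. The set $Q_k$ is bounded, and $(0,\mathrm{id}/k)$ is an interior point of it relative to the hyperplane $\operatorname{tr}\Sigma=1$. So $Q_k$ is a convex body of dimension
$$
k+\frac{k(k+1)}2-1=k^2-\frac{(k-1)(k-2)}2\le k^2 .
$$

The section of $Q_k$ over a positive semidefinite matrix $\Sigma$ is the ellipsoid $\Sigma^{1/2}B_2^k$. Its volume is
$$
(\det\Sigma)^{1/2}\omega_k\le\Big(\frac{\operatorname{tr}\Sigma}k\Big)^{k/2}\omega_k=k^{-k/2}\omega_k .
$$
On the other hand, for every unit vector $x$ both points $(\pm x,\,x\otimes x)$ belong to $Q_k$. Hence $(Q_k-Q_k)\cap\mathbb R^k\supset2B_2^k$, and
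$$
R(Q_k,\mathbb R^k)\ge2\sqrt k.\tag{8}
$$

Now let $1\le m\le n$ and put $k=\min(m,\lfloor n/m\rfloor)$. Then $k\ge\tau(m,n)^2/2$. Write $m=sk+r$ with $0\le r<k$. The product of $s$ copies of $Q_k$ and one copy of $Q_r$, the latter omitted if $r=0$, has dimension at most
$$
sk^2+r^2\le km\le n.
$$
Multiply it by a cube to obtain a body $K$ of dimension exactly $n$. Let $F$ be the $m$-dimensional space of the $x$-coordinates of all the blocks.

Both the volume of the section of the difference body and the maximal volume of a parallel section are multiplicative under products. So (8) gives, with the convention $0^0=1$,
$$
R(K,F)^m\ge(2\sqrt k)^{sk}(2\sqrt r)^r=(2\sqrt k)^m\Big(\frac rk\Big)^{r/2}.
$$
Since $t\log t\ge-1/e$, we have $(r/k)^r\ge e^{-k/e}\ge e^{-m/e}$. Therefore
$$
R(K,F)\ge2e^{-1/(2e)}\sqrt k\ge\sqrt2\,e^{-1/(2e)}\,\tau(m,n)\ge\tau(m,n).
$$
This proves the first assertion of Theorem 2.

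For the second assertion we use the construction of [R1], with one-sided segments in place of symmetric ones. Fix $m$ and $0<\varepsilon<1$. For every sufficiently large $n$ there are points $z_0,\dots,z_d\in S^{m-1}$, where $d=n-m$, such that
$$
\operatorname{conv}(\pm z_0,\dots,\pm z_d)\supset(1-\varepsilon)B_2^m .
$$
Let $y_0,\dots,y_d$ be the vertices of a simplex in $\mathbb R^d$, and put
$$
K=\operatorname{conv}\{(0,y_i),\,(z_i,y_i)\mid 0\le i\le d\}.
$$
Then $(K-K)\cap\mathbb R^m\supset(1-\varepsilon)B_2^m$.

The section of $K$ over the point with barycentric coordinates $t_0,\dots,t_d$ is the Minkowski sum $\sum_it_i[0,z_i]$. By (7), the average of its support function over the sphere equals $\frac12\mathbb E|\theta_1|=1/\kappa_m$. By Urysohn's inequality [S], its volume is at most that of the ball of radius $1/\kappa_m$. Thus $R(m,n)\ge(1-\varepsilon)\kappa_m$ for all large $n$. Together with Theorem 1, this completes the proof of Theorem 2. $\square$

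**Remark.** The maximal section in Theorem 1 cannot be replaced by the section through the barycenter. Let $K$ be a simplex and let $F$ be parallel to an $m$-dimensional face $\Delta$. The section through the barycenter is a translate of $\frac{m+1}{n+1}\Delta$, whereas $(K-K)\cap F\supset\Delta-\Delta$. For this section the ratio is at least $2(n+1)/(m+1)$.

## 4. Covering estimate

We deduce Theorem 3 by applying Theorem 1 to a suitable projection of $K$. We keep the notation $K_y$, $L$ of Section 2 and write $\tau=\tau(m,n)$.

Two known facts are needed. First, if $A,S\subset\mathbb R^m$ are compact convex sets and $S$ is an origin-symmetric body, then a maximal packing gives
$$
N(A,2S)\le\operatorname{vol}(A+S)/\operatorname{vol}(S).\tag{9}
$$
Second, by Milman's theorem [M], every origin-symmetric convex body $S\subset\mathbb R^m$ has an $M$-ellipsoid. This is an origin-symmetric ellipsoid $\mathcal E$ with $N(S,\mathcal E)\le C^m$ and $N(\mathcal E,S)\le C^m$.

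**Proof of Theorem 3.** The average of $\operatorname{vol}(Z\cap(z-Z))$ over $z\in2Z$ equals $2^{-m}\operatorname{vol}(Z)$. So $Z$ contains a translate of an origin-symmetric body $S$ with $\operatorname{vol}(S)\ge2^{-m}\operatorname{vol}(Z)$.

By (1) and the maximality of $Z$, we have $\operatorname{vol}(K_y+Z)\le2^m\operatorname{vol}(Z)$ for all $y\in D$. Hence (9) gives $N(K_y,2S)\le4^m$. After a linear change of coordinates in $F$, we may assume that $B_2^m$ is an $M$-ellipsoid of $S$. Then
$$
N(K_y,B_2^m)\le C^m\qquad\text{for all }y\in D.\tag{10}
$$

Let $\mathcal E$ be an $M$-ellipsoid of $L$, with semiaxes $t_1\ge\dots\ge t_m$, and let $k$ be the number of semiaxes larger than $\tau$. We claim that
$$
\prod_{i=1}^m\max(t_i,\tau)\le C^m\tau^m.\tag{11}
$$
For $k=0$ there is nothing to prove. Otherwise let $P$ be the orthogonal projection of $F$ onto the span $E$ of the $k$ longest axes, and consider the body
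$$
K'=\{(Px,y)\mid(x,y)\in K\}\subset E\times\mathbb R^d .
$$
Its sections parallel to $E$ are the sets $PK_y$, and $(K'-K')\cap E=PL$ by (1). Note that $\tau(k,k+d)\le\sqrt{m/k}\;\tau$ and $(m/k)^k\le e^m$. Theorem 1 for $K'$ and (10) now give
$$
\omega_k\prod_{i=1}^kt_i=\operatorname{vol}(P\mathcal E)\le C^m\operatorname{vol}(PL)\le C^m\tau^k\max_{y\in D}\operatorname{vol}(PK_y)\le C^m\tau^k\omega_k .
$$
This proves (11).

The ellipsoid with the same axes as $\mathcal E$ and with semiaxes $\max(t_i,\tau)$ contains both $\mathcal E$ and $\tau B_2^m$. So (9) and (11) imply $N(\mathcal E,\tau B_2^m)\le C^m$. Finally,
$$
N(L,\tau Z)\le N(L,\tau S)\le N(L,\mathcal E)\,N(\mathcal E,\tau B_2^m)\,N(B_2^m,S)\le C^m.\qquad\square
$$

Since $\tau\ge1$, inequality (9) gives $N(\tau S,S)\le(3\tau)^m$. Therefore $L$ can be covered by $(C\tau)^m$ translates of $Z$, each of which has the form $(K+x)\cap F$. We arrive at the following statement, which should be compared with the estimates of order $(Cn/m)^m$ in [Ro].

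**Corollary 2.** *Let $K\subset\mathbb R^n$ be a convex body and let $\mu$ be any Borel measure on an $m$-dimensional subspace $F$. Then*
$$
\mu\big((K-K)\cap F\big)\le\big(C\,\tau(m,n)\big)^m\sup_{x\in\mathbb R^n}\mu\big((K+x)\cap F\big).\qquad\square
$$
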